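# Polynomial Hardness for Geometric Bin Packing in Fixed Dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

Given axis-parallel boxes in $\mathbb R^d$, the Geometric Bin Packing problem asks to pack them, without rotation, into as few unit cubes as possible. For fixed $d$, the best known asymptotic approximation ratio is exponential in $d$, while the best known hardness is the factor $1+1/2196$ inherited from the plane. It has been open whether the hardness grows with $d$ at all. We show that it grows polynomially.

1. For every sufficiently large constant $d$, no polynomial-time algorithm has asymptotic ratio $d^{1/4000}$, unless $\mathbf{NP}\subseteq\mathbf{BPP}$.
2. The bound holds even if every side is longer than $1/3$. Such instances admit an $O(d)$-approximation, so their optimal ratio is $d^{\Theta(1)}$.

The reduction starts from a fine-grained hardness of covering hypergraphs of constant uniformity, in the form that Anand and Lee used for $k$-Median. We take a high power of the hypergraph and realize its stars as bins.

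## 1 Introduction

In $d$-dimensional Geometric Bin Packing, the input is a list of axis-parallel boxes with rational side lengths in $(0,1]$. They must be translated into copies of $[0,1]^d$, called *bins*, so that boxes in the same bin have disjoint interiors. The goal is to minimize the number of bins. An algorithm has *asymptotic ratio* $R$ if it always uses at most $R\cdot\mathrm{OPT}+o(\mathrm{OPT})$ bins. Throughout, $d$ is a constant, and the exponent of the running time may depend on it.

For $d=1$, every ratio above $1$ is achievable [10], and recent lower bounds concern the additive error [9, 16]. For $d=2$, Bansal, Correa, Kenyon and Sviridenko [4] ruled out an asymptotic approximation scheme, and Chlebík and Chlebíková [7] obtained the explicit hardness $1+1/2196$. For general $d$, Caprara [6] achieved the ratio $T_\infty^{d-1}$, where $T_\infty\approx1.691$. The survey of Christensen, Khan, Pokutta and Tetali [8] lists a hardness that grows with $d$ among the main open problems of the area.

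The corresponding question for Vector Bin Packing is settled. That problem admits the ratio $\ln d+O(1)$ [3], and Sandeep [19] proved an $\Omega(\log d)$ hardness by representing set systems of bounded size and frequency with vectors. Ray and Sandeep [17] then studied boxes. They proved a $d^{1-\epsilon}$ hardness when $d$ is part of the input. They left fixed $d$ open and identified an obstruction to the exact geometric analogue of Sandeep's representation. To our knowledge, the planar constant has remained the best lower bound for fixed $d$.

Our main result is the following.

**Theorem 1.1.** *For every sufficiently large constant $d$, no polynomial-time algorithm for $d$-dimensional Geometric Bin Packing has asymptotic ratio $d^{1/4000}$, unless $\mathbf{NP}\subseteq\mathbf{BPP}$. This holds even when all side lengths exceed $1/3$.*

In particular, boxes are exponentially harder to pack than vectors, in terms of the achievable ratio.

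For boxes with all sides above $1/3$, the theorem is tight up to the exponent. Each such box contains a point of $\{1/3,2/3\}^d$ in its interior, so a bin holds at most $2^d$ of them. The subsets that fit in a bin can therefore be listed in polynomial time, and the greedy Set Cover algorithm has ratio $1+d\ln2$.

### 1.1 Overview

We view vertex cover in a hypergraph as a packing problem. The hyperedges are the items, and a bin should hold the hyperedges through one vertex, that is, a *star*.

**Covering.** Our encoding needs a dimension that is at least exponential in the number of vertices describing an item. Vertex cover in $r$-uniform hypergraphs has an $r$-approximation, so a direct reduction would give at most a logarithmic gap. We therefore keep $r$ constant and pass to the $t$-th power of the hypergraph. A hyperedge $e_1\times\dots\times e_t$ of the power has up to $r^t$ vertices, but only $rt$ numbers describe it.

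An ordinary gap for vertex cover need not grow under powering. What we need is the idea behind the $k$-Median hardness of Anand and Lee [1]. They start from hypergraphs of constant uniformity in which either a small set meets almost all hyperedges, or sets of *every* density do no better than random sets. This allows them to apply the soundness guarantee twice, to two sets derived from one solution. We apply it $t$ times, once per factor, at densities as small as $2^{-r^t}$. The resulting gap is $2^{\Omega(t)}$, and the dimension will be $2^{O(t)}$.

**Boxes.** Stars cannot be represented exactly. If two pairs of boxes each fit side by side along the same axis, then so does a pair that mixes them. We settle for bins that are close to stars.

As in [4], the sides that matter have length $1/2\pm\delta$. Give the members of a star distinct symbols from $[Q]$, and fix a random tournament on $[Q]$. The member with symbol $p$ has length $1/2-\delta$ on an axis reserved for $p$. The members whose symbols are beaten by $p$ have length $1/2+\delta$ there. The star then fits in a bin. If different stars use different values of $\delta$, then boxes from different stars are separated in this way only when the arc between them agrees with the order of their $\delta$'s. This should fail for some pair, since the tournament is far from transitive.

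To place $2^{\mathrm{poly}(d)}$ boxes in a bin, we replace symbols by strings, called *addresses*. An address has $t$ levels, one for each factor of the power. Two members of a star are separated at the first level where their addresses differ.

The analysis splits an arbitrary bin into families whose addresses are well spread, and uses a spectral estimate to find a common vertex in each family. Both steps are adapted from lifting theorems in communication complexity [11, 12]. One more difficulty is that two short sides always fit together, whatever their $\delta$'s. We make the axis of each short side depend on a symbol of the last level. A packing can then exploit this freedom only by fixing such symbols, which costs more than it gains.

**Discussion and Future Work.** We have not optimized the exponent $1/4000$. The gap to the exponential upper bound for general boxes remains open. By the greedy bound above, a superlinear hardness would need bins holding more than $2^{O(d)}$ boxes. Our reduction samples the power hypergraph, in the manner of Trevisan [20], and derandomizing this step would give the theorem under $\mathbf P\ne\mathbf{NP}$.

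## 2 Realizing stars as bins

This section proves the geometric statement behind Theorem 1.1. Let $r=4$, let $t$ be a large integer, and set
$$m=r^t,\qquad \ell=(t-1)m,\qquad Q=2^{100r^2t},\qquad N=Q^\ell .$$
All estimates below assume that $t$ exceeds an absolute constant.

Let $C=C_1\cup\dots\cup C_t$ be a disjoint union of sets of *coordinates*, with $|C_j|=m$ for $j<t$ and $|C_t|=\ell$. Write $C_{<j}=C_1\cup\dots\cup C_{j-1}$. An *address* is a string $z\in[Q]^C$. Its restrictions to $C_j$ and $C_{<j}$ are denoted $z^j$ and $z^{<j}$. We call $z^{<t}$ its *prefix* and $z^t$ its *suffix*. There are $N$ prefixes and $N$ suffixes.

Let $V=[n]$. An *item* is a tuple $\alpha=(e_1,\dots,e_t,z)$, where $e_j\in V^r$ and $z$ is an address. We write $v\in e_j$ if $v$ is an entry of $e_j$, and then say that $\alpha$ *contains $v$ at level $j$*. A *key* of $\alpha$ is a tuple $\mathbf v\in V^t$ with $v_j\in e_j$ for all $j$.

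A collection of items is *simple* if any two members that have the same prefix and a common key have different suffixes and only one common key.

A *tile* is a triple $(\mathbf v,x,Y)$, where $\mathbf v\in V^t$, $x$ is a prefix, and $Y$ is a set of suffixes obtained by fixing fewer than $m$ coordinates. Its *size* is $|Y|$. It *captures* the items that have $\mathbf v$ as a key, prefix $x$, and suffix in $Y$.

**Theorem 2.1.** *One can assign to each item, in polynomial time for fixed $t$, a box in dimension $2\ell r^2Q^2$ with all sides in $(1/3,1]$, so that the following hold for every simple collection.*

*(a) All members with a given key fit in one bin.*

*(b) If a subfamily $F$ fits in one bin, then some set of tiles of total size at most $3N^2$ captures all but at most $2N^2Q^{-m/50}$ items of $F$.*

The bin in (a) is captured by tiles of total size $N^2$. Thus (b) says that no bin does much better. Section 2.1 defines the boxes and proves (a), and Sections 2.2–2.4 prove (b).

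### 2.1 Construction

We orient every pair $\{(p,a),(p',b)\}$ of elements of $[Q]\times[r]$ with $p\ne p'$. For a sign pattern $\sigma\in\{+,-\}^{r\times r}$, let $B_\sigma$ be the set of pairs $(p,p')$ with $p\neq p'$ such that, for all $a,b\in[r]$,
$$(p,a)\to(p',b)\iff\sigma(a,b)=+ .$$
Define the $Q\times Q$ matrix $R_\sigma$ by $R_\sigma(p,p')=2^{r^2}\mathbf 1[(p,p')\in B_\sigma]-1$.

**Lemma 2.2.** *There is an orientation for which every $R_\sigma$ has operator norm at most $Q^{0.8}$.*

*Proof.* Orient the pairs independently and uniformly. Let $T$ be the strictly upper or strictly lower triangular part of some $R_\sigma$. Its entries are independent, have mean zero, and are bounded by $2^{r^2}$ in absolute value. A term $T_{ij}T_{kj}T_{kl}T_{il}$ has mean zero unless $i=k$ or $j=l$, so
$$\mathbb E\|T\|^4\le \mathbb E\,\mathrm{tr}\big((TT^{\mathsf T})^2\big)\le 2^{4r^2+1}Q^3 .$$
There are $2^{r^2+1}$ such parts. By Markov's inequality, with positive probability all have norm at most $Q^{0.8}/3$. The diagonal part of $R_\sigma$ has norm $1$. ∎

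Fix such an orientation. It can be found by exhaustive search, as $t$ is a constant. Also fix a map $i\mapsto i^*$ from $C$ to $C_t$ that is the identity on $C_t$ and sends $C_{<t}$ bijectively onto $C_t$.

Choose a linear order on each $[Q]^{C_j}$. For each level $j$, order the tuples $(z^1,\dots,z^{j-1},v)$ with $v\in V$ lexicographically. Let $\delta_j(z^{<j},v)$ be the rank of the tuple divided by $7Nn$, a number in $(0,1/7]$. For an item $\alpha=(e_1,\dots,e_t,z)$ and $a\in[r]$, put
$$\delta_j(\alpha,a)=\delta_j(z^{<j},e_j(a)).$$

There is one axis for each tuple $(i,a,b,p,q)\in C\times[r]^2\times[Q]^2$. If $i\in C_j$, the length of the box of $\alpha$ on this axis is
$$
\begin{cases}
\frac12-\delta_j(\alpha,a) & \text{if } z_i=p \text{ and } z_{i^*}=q \quad(\text{a \emph{short} side}),\\[2pt]
\frac12+\delta_j(\alpha,b) & \text{if } z_i\ne p \text{ and } (p,a)\to(z_i,b)\quad(\text{a \emph{long} side}),\\[2pt]
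1&\text{otherwise.}
\end{cases}
$$
All lengths exceed $1/3$. Each box has exactly one short side for each triple $(i,a,b)$.

*Proof of Theorem 2.1(a).* Consider the members with key $\mathbf v$. By simplicity, their addresses are distinct. For each such member $\alpha$ and each level $j$, choose a position $a_j(\alpha)$ at which $v_j$ occurs in $e_j$. Push the box to the upper end of the axes
$$(i,\,a_j(\alpha),\,b,\,z_i,\,z_{i^*}),\qquad j\in[t],\ i\in C_j,\ b\in[r],$$
and to the lower end of every other axis.

Take two members $\alpha,\alpha'$ with addresses $z,z'$. Let $j$ be the first level at which the addresses differ, and choose $i\in C_j$ with $z_i\ne z_i'$. Put $a=a_j(\alpha)$ and $b=a_j(\alpha')$. Then $\delta_j(\alpha,a)=\delta_j(\alpha',b)=:\delta$. By symmetry we may assume $(z_i,a)\to(z_i',b)$. On the axis $(i,a,b,z_i,z_{i^*})$, the box of $\alpha$ occupies $[\frac12+\delta,1]$ and the box of $\alpha'$ occupies $[0,\frac12+\delta]$. ∎

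### 2.2 Analysis: Spread families intersect

For the rest of the section, fix a packed bin. All families are subfamilies of its items.

Each short side occupies an interval whose interior contains $1/3$ or $2/3$. Give it the *side bit* $0$ if the interior contains $1/3$, and $1$ otherwise. Two short sides on the same axis with equal side bits overlap. Each item has $r^2$ side bits at each coordinate $i$, indexed by $(a,b)$.

**Lemma 2.3.** *Let $\alpha,\alpha'$ be distinct items in the bin, with addresses $z,z'$. There are a level $j$ and a coordinate $i\in C_j$ at which one of the following holds.*

*(S1) We have $z_{i^*}=z'_{i^*}$, and the two items have different side bits at $i$.*

*(S2) We have $z_i\ne z_i'$ and, possibly after exchanging the two items, there are $a,b$ with $(z_i,a)\to(z_i',b)$ and $\delta_j(\alpha,a)\ge\delta_j(\alpha',b)$.*

*Proof.* On some axis, the two boxes occupy intervals with disjoint interiors. The lengths there sum to at most $1$. So either both sides are short, which gives (S1), or one is short and the other is long, which gives (S2). ∎

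The *mark* of an item at $k\in C_{<t}$ is the symbol $z_k$. Its mark at $k\in C_t$ consists of $z_k$ together with its side bits at the two coordinates $i$ with $i^*=k$. A family *agrees on* $I\subseteq C$ if all its items have the same marks on $I$.

By Lemma 2.3, distinct items cannot have the same marks everywhere. Since $2^{2r^2\ell}\le Q^{m/50}$, a family that agrees on $I$ has size at most
$$Q^{m/50}N^2Q^{-|I|}.\tag{1}$$

A nonempty family is *$A$-spread outside $I$* if, for every nonempty $J\subseteq C\setminus I$, each assignment of marks to $J$ occurs in at most an $AQ^{-0.9|J|}$ fraction of its items. Set
$$c_0=16^{-(r^2+1)},\qquad A_0=r/c_0 .$$

**Lemma 2.4.** *Let $C_{<j}\subseteq I$ and $C_j\not\subseteq I$. Suppose that $F\cup F'$ agrees on $I$, and that $F$ and $F'$ are both $A_0$-spread outside $I$. Then independent uniform items of $F$ and $F'$ share a vertex at level $j$ with probability at least $c_0$. The case $F=F'$ is allowed.*

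*Proof.* Suppose the probability is below $c_0$. We will find a pair that violates Lemma 2.3.

Each symbol corresponds to at most $2^{2r^2}\le Q^{0.05}$ marks. So, for nonempty $J\subseteq C\setminus I$, each value of $z|_J$ has probability at most $A_0Q^{-0.85|J|}$ in either family.

*Fixing the comparisons.* We use the median argument familiar from the same-type lemma [5]. Let $X,X'$ be independent random elements of a finite ordered set with $\Pr[X=X']\le1/4$. We claim that one can restrict each to a set of probability at least $1/4$, so that one set lies strictly below the other.

Choose a median of each. If the medians differ, keep the two outer halves. If both equal $\theta$, then one variable, say $X$, equals $\theta$ with probability at most $1/2$. Then one of the pairs of events $(X<\theta,\ X'\ge\theta)$ and $(X>\theta,\ X'\le\theta)$ works.

Apply the claim successively to $r^2+1$ comparisons: $e_j(a)$ against $e'_j(b)$ for all $a,b$, and $z^j$ against $z'^j$. Initially, each comparison is a tie with probability below $c_0$. For the last one, this holds because $C_j\not\subseteq I$. Each application multiplies the tie probabilities by at most $16$, so the claim remains applicable.

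We obtain $G\subseteq F$ and $G'\subseteq F'$, each of relative size at least $\sqrt{c_0}$, such that every comparison has a fixed strict outcome on $G\times G'$.

It follows that for each level $h\ge j$ and all $a,b$, the difference
$$\delta_h(\alpha',b)-\delta_h(\alpha,a)$$
has a fixed nonzero sign $\sigma_h(a,b)$ on $G\times G'$. Indeed, all these items have the same $z^{<j}$. For $h=j$, the sign is therefore decided by the vertices. For $h>j$, it is decided by $z^j$ and $z'^j$. For $i\in C_h\setminus I$, write $B_i=B_{\sigma_h}$ and $R_i=R_{\sigma_h}$.

*Finding the pair.* Let $\mu_J$ and $\mu'_J$ be the probability vectors of $z|_J$ in $G$ and in $G'$. Their entries are at most $A_1Q^{-0.85|J|}$, where $A_1=A_0/\sqrt{c_0}$. The same bound then holds for their squared Euclidean norms. For independent uniform items of $G$ and $G'$, Lemma 2.2 gives
$$
\begin{aligned}
\mathbb E\prod_{i\in C\setminus I}\big(1+R_i(z_i,z_i')\big)
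&=1+\sum_{\emptyset\ne J\subseteq C\setminus I}\mu_J^{\mathsf T}\Big(\bigotimes_{i\in J}R_i\Big)\mu'_J\\
&\ge1-A_1\big((1+Q^{-0.05})^{2\ell}-1\big)>0,
\end{aligned}
$$
because $\ell Q^{-0.05}\to0$ as $t\to\infty$. Hence some $\alpha\in G$ and $\alpha'\in G'$ satisfy $(z_i,z_i')\in B_i$ for every $i\notin I$.

Their addresses differ exactly on $C\setminus I$, so they are distinct items. At each coordinate outside $I$, every arc runs from the smaller $\delta$ to the strictly larger one, so (S2) fails everywhere. If $z_{i^*}=z'_{i^*}$, then $i^*\in I$, so the side bits at $i$ agree and (S1) fails. This contradicts Lemma 2.3. ∎

### 2.3 Decomposing one level

Put $\eta=c_0^2/(4r^2)$ and $\Gamma=\eta^{-1}\big(1+\ln(Q^{m/50}N^2)\big)$. Then $\Gamma=O(t^24^t)$, whereas $Q^{0.05}=2^{80t}$. Consequently,
$$\Gamma\sum_{h\ge1}Q^{-0.05h}\le\frac1t,\qquad(\Gamma+2)^t\le Q^t\le Q^{m/100}.\tag{2}$$

**Lemma 2.5.** *Let $F$ agree on $I$, where $C_{<j}\subseteq I$ and $C_j\not\subseteq I$. Then $F$ can be partitioned so that each part agrees on $I\cup J$ for an associated set $J\subseteq C\setminus I$, and the following hold.*

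1. *For each $h\ge1$, at most $\Gamma Q^{0.9h}$ parts have $|J|=h$.*
2. *If $C_j\not\subseteq I\cup J$, then all items of the part contain a common vertex at level $j$.*
3. *With at most one exception, the parts with $J=\emptyset$ are designated* degenerate*. There are at most $\Gamma$ degenerate parts, and the items of each contain two distinct common vertices at level $j$.*

*Proof.* We remove parts greedily. Let $F'$ be the current nonempty remainder. Choose $J\subseteq C\setminus I$, possibly empty, and an assignment of marks to $J$, to maximize $|G|Q^{0.9|J|}$, where $G\subseteq F'$ consists of the items with those marks. By maximality, $|G|\ge Q^{-0.9|J|}|F'|$, and $G$ is $1$-spread outside $I\cup J$.

If $C_j\subseteq I\cup J$, remove $G$ as a part. Otherwise, let $\mu(v)$ be the fraction of $G$ containing $v$ at level $j$. Lemma 2.4 gives $\sum_v\mu(v)^2\ge c_0$. Since $\sum_v\mu(v)\le r$, some vertex $v$ has $\mu(v)\ge1/A_0$. There are two cases.

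- If $J=\emptyset$ and some two distinct vertices occur together at level $j$ in at least an $\eta$ fraction of $G$, remove the items containing both as a degenerate part.
- Otherwise, remove the items of $G$ that contain $v$ at level $j$.

A step with $|J|=h$ removes at least an $\eta Q^{-0.9h}$ fraction of the remainder. By (1), there are at most $\Gamma Q^{0.9h}$ such steps, for every $h\ge0$.

It remains to show that the nondegenerate parts with $J=\emptyset$ all use the same vertex, so that they can be merged into one. Suppose that two of them, $G_1$ and $G_2$, use vertices $v_1\ne v_2$. Each is at least a $1/A_0$ fraction of a $1$-spread family, so both are $A_0$-spread outside $I$.

Let $\mu_k(u)$ be the fraction of $G_k$ containing $u$ at level $j$. Since the first case did not apply when $G_k$ was removed, $\mu_k(u)\le\eta A_0$ for all $u\ne v_k$. Random items of $G_1$ and $G_2$ therefore share a vertex at level $j$ with probability at most
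$$\sum_u\mu_1(u)\mu_2(u)\le\mu_2(v_1)+\eta A_0\sum_{u\ne v_1}\mu_2(u)\le(r+1)\eta A_0<c_0 .$$
This contradicts Lemma 2.4. ∎

### 2.4 Final accounting

*Proof of Theorem 2.1(b).* We decompose the bin level by level. Each family in the process carries a set $I$ on which it agrees and a counter $s$. Its *weight* is $Q^{-|I|+0.05s}$. A family entering level $j$ will satisfy
$$C_{<j}\subseteq I,\qquad |I\setminus C_{<j}|\le s<m .\tag{3}$$
We begin at level $1$ with the whole bin, $I=\emptyset$ and $s=0$.

Given a family at level $j$, apply Lemma 2.5, which is allowed by (3). Each part receives the set $I\cup J$ and the counter $s+|J|$. If this counter is at least $m$, the part is *discarded*. Otherwise $C_j\not\subseteq I\cup J$, so the part has a common vertex at level $j$, and we continue as follows.

- If $j=t$, the part is *final*.
- If $j<t$, split it according to $z^j$. Each piece enters level $j+1$ with the set $I\cup J\cup C_j$ and the same counter. This preserves (3). There are at most $Q^{|C_j\setminus(I\cup J)|}$ pieces, so splitting does not increase the total weight.

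A part with $|J|=h$ has $Q^{-0.95h}$ times the weight of its parent. By Lemma 2.5 and (2), the nondegenerate parts together have at most $1+1/t$ times the parent's weight. All parts together have at most $\Gamma+2$ times that weight. Hence the discarded and final parts have total weight at most $Q^{m/100}$. We treat them in three groups.

*Discarded parts.* By (1), a discarded part of weight $w$ has at most $Q^{m/50}N^2Q^{-m/20}w$ items. In total, these parts contain at most $N^2Q^{-m/50}$ items.

*Final parts that are degenerate or descend from a degenerate part.* The items of such a part have the same prefix and two common keys. By simplicity, the part has only one item. Every final part has $|I|\le\ell+m$, so its weight is at least $Q^{-\ell-m}$. The number of these items is therefore at most $Q^{\ell+m+m/100}\le N^2Q^{-m/50}$.

*Other final parts.* These have total weight at most $(1+1/t)^t<3$. The items of such a part have a common key and a common prefix, and they agree on the fewer than $m$ coordinates of $I\cap C_t$. They are captured by one tile of size $N^2Q^{-|I|}$, which is at most $N^2$ times the weight of the part. These tiles have total size at most $3N^2$. ∎

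## 3 Hardness

We now prove the main theorem, restated here.

**Theorem 1.1.** *For every sufficiently large constant $d$, no polynomial-time algorithm for $d$-dimensional Geometric Bin Packing has asymptotic ratio $d^{1/4000}$, unless $\mathbf{NP}\subseteq\mathbf{BPP}$. This holds even when all side lengths exceed $1/3$.*

The starting point is the following hardness of covering. Recall that $r=4$.

**Theorem 3.1.** *Fix $\epsilon>0$. Given a set $V$ and an explicit distribution $\mathcal D$ on $V^r$ with uniform marginals, it is NP-hard to tell which of the following holds for $e\sim\mathcal D$.*

- *YES: Some $U\subseteq V$ with $|U|=|V|/2$ contains an entry of $e$ with probability at least $1-\epsilon$.*
- *NO: Every $f:V\to[0,1]$ satisfies $\mathbb E\prod_{a=1}^r f(e(a))\ge(\mathbb E f)^r-\epsilon$.*

Anand and Lee [1, Theorem 3.1] prove such a gap for sets under the Unique Games Conjecture, for every $r\ge3$ and with $|U|=|V|/(r-1)$. We can afford the weaker density $1/2$ at $r=4$. For these parameters, a test of Håstad [13] makes the conjecture unnecessary; see also Holmerin [14]. We claim no novelty for Theorem 3.1 and include its proof in Section 3.1.

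Because the NO case covers all densities, it passes to powers.

**Lemma 3.2.** *In the NO case, let $e_1,\dots,e_t$ be independent samples from $\mathcal D$. Every $f:V^t\to[0,1]$ with mean $\beta$ satisfies*
$$\mathbb E\prod_{\mathbf a\in[r]^t}f\big(e_1(a_1),\dots,e_t(a_t)\big)\ge\beta^{r^t}-r^t\epsilon .$$

*Proof.* We prove the bound with error $\epsilon_t=(1+r+\dots+r^{t-1})\epsilon$ by induction. The case $t=1$ is the hypothesis. For fixed $e_2,\dots,e_t$, let
$$g(v)=\prod_{a_2,\dots,a_t}f\big(v,e_2(a_2),\dots,e_t(a_t)\big).$$
Applying the hypothesis to $g$, and then Jensen's inequality, bounds the desired expectation below by $\bar g^{\,r}-\epsilon$, where $\bar g=\mathbb E_{v,e_2,\dots,e_t}\,g(v)$. The induction hypothesis for each $f(v,\cdot)$, together with Jensen's inequality, gives $\bar g\ge\beta^{r^{t-1}}-\epsilon_{t-1}$. The map $u\mapsto u^r$ is increasing and $r$-Lipschitz on $[0,1]$, so the total error is at most $r\epsilon_{t-1}+\epsilon=\epsilon_t$. ∎

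*Proof of Theorem 1.1.* Let $t=\lfloor(\log_2d)/3203\rfloor$, and take the parameters of Section 2. The dimension $2\ell r^2Q^2$ is at most $2^{3203t}\le d$. We pad the boxes to dimension $d$ with sides of length $1$. Define the constants
$$\kappa=2^{-m-1},\qquad\rho=\frac{\kappa}{160\,r^{2t}},\qquad\epsilon=\min\Big\{\frac{\kappa}{r^t},\ \frac{2^{-t}}{10\,tN^2}\Big\}.$$
Note that $\kappa\rho\ge Q^{-m/100}$.

Start with an instance of Theorem 3.1. Let $L\ge tr^2N$ be a sufficiently large constant divisible by $1/\rho$. Replace each vertex by $L$ copies, and let each entry of a sampled tuple choose a copy independently and uniformly. This preserves the YES case. It also preserves the NO case, as one sees by averaging $f$ over the copies.

Call the new instance $(V,\mathcal D)$, and let $n=|V|$. Two independent samples share a vertex with probability at most $r^2/n$. They share two distinct vertices with probability at most $r^4/(nL)$.

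For each of the $N^2$ addresses $z$, create $M=\rho n^t$ items $(e_1,\dots,e_t,z)$, drawing all tuples independently from $\mathcal D$. Call an item *spoiled* if it violates simplicity together with some other item. A union bound over partners with the same address, and over partners with the same prefix and two common keys, shows that an item is spoiled with probability at most
$$M\Big(\frac{r^2}{n}\Big)^t+MNt\Big(\frac{r^2}{n}\Big)^{t-1}\frac{r^4}{nL}\le2\rho r^{2t}=\frac{\kappa}{80}.$$
Delete all spoiled items. The rest form a simple collection, and their boxes from Theorem 2.1 are our instance. Its size is polynomial, since $t$ is a constant.

**YES case.** By Theorem 2.1(a), the items with a key in $U^t$ fit in $2^{-t}n^t$ bins. The expected number of other items is at most $t\epsilon MN^2\le2^{-t}n^t/10$. Give each of them its own bin. By Markov's inequality, with probability at least $0.9$,
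$$\mathrm{OPT}\le2^{1-t}n^t.\tag{4}$$

**NO case.** Fix a set $\mathcal T$ of tiles of total size at most $N^2n^t/4$. For an address with prefix $x$ and suffix $y$, let
$$U_{x,y}=\{\mathbf v:\ (\mathbf v,x,Y)\in\mathcal T\text{ for some }Y\ni y\}.$$
Then $\sum_{x,y}|U_{x,y}|\le N^2n^t/4$, so at least half of the addresses have $|U_{x,y}|\le n^t/2$. For such an address, apply Lemma 3.2 to the indicator of the complement of $U_{x,y}$. Each item sampled there escapes $\mathcal T$ with probability at least $2^{-m}-r^t\epsilon\ge\kappa$.

Thus the expected number of sampled items that escape $\mathcal T$ is at least $\kappa MN^2/2$. By the Chernoff bound, fewer than $\kappa MN^2/4$ escape with probability at most $\exp(-\kappa\rho n^tN^2/16)$.

The number of possible tiles is at most $n^tN(\ell Q+1)^m\le n^tNQ^{2m}$. Since $N\ge Q^{3m}$, we have $\kappa\rho N/16\ge2Q^{2m}$. A union bound over all sets of tiles shows that, with probability at least $0.9$, *every* $\mathcal T$ of total size at most $N^2n^t/4$ misses at least $\kappa MN^2/4$ sampled items.

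With probability at least $0.9$, at most $\kappa MN^2/8$ items are spoiled. When both events hold, every such $\mathcal T$ misses at least
$$\frac{\kappa MN^2}{8}\ge\frac18\,n^tN^2Q^{-m/100}$$
items of our instance.

Suppose now that the instance fits in at most $n^t/12$ bins. Theorem 2.1(b) gives tiles of total size at most $N^2n^t/4$ that miss at most $\frac16n^tN^2Q^{-m/50}$ items. This is a contradiction. Hence, with probability at least $0.8$,
$$\mathrm{OPT}>n^t/12.\tag{5}$$

The ratio between the bounds in (5) and (4) is $2^t/24$, which exceeds $3d^{1/4000}$ for large $d$. An algorithm with asymptotic ratio $d^{1/4000}$ uses at most $2d^{1/4000}\,\mathrm{OPT}+O(1)$ bins. If $L$, and hence $n$, is large enough, it uses at most $n^t/12$ bins whenever (4) holds. It therefore distinguishes the two cases with bounded error, which gives $\mathbf{NP}\subseteq\mathbf{BPP}$. ∎

### 3.1 Proof of Theorem 3.1

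A Label Cover instance consists of a biregular bipartite graph with sides $W,W'$, alphabets $\Sigma,\Sigma'$, and a map $\pi_{wu}:\Sigma\to\Sigma'$ for each edge $wu$ with $w\in W$ and $u\in W'$. A labeling $\lambda$ satisfies $wu$ if $\pi_{wu}(\lambda(w))=\lambda(u)$.

**Theorem 3.3 ([2, 18]).** *For every $\gamma>0$, there are finite alphabets for which it is NP-hard to distinguish Label Cover instances in which all edges can be satisfied from those in which at most a $\gamma$ fraction can be satisfied.*

Assume that $\epsilon<1$ is rational, and take $\gamma=\epsilon^2$. Let $V=W\times\{\pm1\}^\Sigma$. A sample from $\mathcal D$ is drawn as follows.

- Choose a uniform $u\in W'$ and two independent uniform neighbors $w,w'$ of $u$.
- Choose uniform $x,x'\in\{\pm1\}^\Sigma$ and $\zeta\in\{\pm1\}^{\Sigma'}$.
- Choose $\nu,\nu'\in\{\pm1\}^\Sigma$ with independent entries, each equal to $-1$ with probability $\epsilon/2$.
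- With products taken coordinatewise, output
$$(w,x),\quad\big(w,\ x\,\nu\,(\zeta\circ\pi_{wu})\big),\quad(w',x'),\quad\big(w',\ -x'\,\nu'\,(\zeta\circ\pi_{w'u})\big).$$

Each of the four entries is uniform on $V$.

**Completeness.** Given a labeling $\lambda$ that satisfies all edges, let $U=\{(w,x):x_{\lambda(w)}=-1\}$. The product of the four relevant bits is $-\nu_{\lambda(w)}\nu'_{\lambda(w')}$. It equals $-1$ with probability at least $1-\epsilon$, and in that event some entry lies in $U$.

**Soundness.** Let $f:V\to[0,1]$, and write $f_w=f(w,\cdot)$. We use standard Fourier notation [15]. For $S\subseteq\Sigma$, let $\mathrm{odd}_{wu}(S)$ be the set of labels in $\Sigma'$ with an odd number of $\pi_{wu}$-preimages in $S$. Its size has the same parity as $|S|$. Define
$$a_u(T)=\mathbb E_{w\sim u}\sum_{S:\ \mathrm{odd}_{wu}(S)=T}\widehat{f_w}(S)^2(1-\epsilon)^{|S|}.$$
These numbers are nonnegative, and $\sum_Ta_u(T)\le1$ by Parseval's identity. Expanding the four factors gives
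$$\mathbb E\prod_{a=1}^4f(e(a))=\mathbb E_u\sum_{T\subseteq\Sigma'}(-1)^{|T|}a_u(T)^2 .$$
Since $a_u(\emptyset)\ge\mathbb E_{w\sim u}\widehat{f_w}(\emptyset)^2$, Jensen's inequality shows that the term $T=\emptyset$ contributes at least $(\mathbb Ef)^4$.

To bound the other terms, consider a random labeling. Each $u$ picks $T$ with probability $a_u(T)$, and each $w$ picks $S$ with probability $\widehat{f_w}(S)^2$. Any remaining probability goes to the empty set. Each vertex then takes a uniform element of its set as its label, or an arbitrary label if the set is empty.

If $\mathrm{odd}_{wu}(S)=T\ne\emptyset$, the edge $wu$ is satisfied with probability at least $1/|S|\ge\epsilon(1-\epsilon)^{|S|}$. Therefore
$$\gamma\ge\epsilon\,\mathbb E_u\sum_{T\ne\emptyset}a_u(T)^2 .$$
The terms with $T\ne\emptyset$ thus contribute at least $-\epsilon$, which proves Theorem 3.1. ∎

## References

[1] A. Anand and E. Lee. Separating $k$-Median from the supplier version. arXiv:2401.13819, 2024.

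[2] S. Arora, C. Lund, R. Motwani, M. Sudan, and M. Szegedy. Proof verification and the hardness of approximation problems. *J. ACM*, 1998.

[3] N. Bansal, A. Caprara, and M. Sviridenko. A new approximation method for set covering problems, with applications to multidimensional bin packing. *SIAM J. Comput.*, 2009.

[4] N. Bansal, J. R. Correa, C. Kenyon, and M. Sviridenko. Bin packing in multiple dimensions: inapproximability results and approximation schemes. *Math. Oper. Res.*, 2006.

[5] I. Bárány and P. Valtr. A positive fraction Erdős–Szekeres theorem. *Discrete Comput. Geom.*, 1998.

[6] A. Caprara. Packing $d$-dimensional bins in $d$ stages. *Math. Oper. Res.*, 2008.

[7] M. Chlebík and J. Chlebíková. Hardness of approximation for orthogonal rectangle packing and covering problems. *J. Discrete Algorithms*, 2009.

[8] H. I. Christensen, A. Khan, S. Pokutta, and P. Tetali. Approximation and online algorithms for multidimensional bin packing: a survey. *Computer Science Review*, 2017.

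[9] I. Doron-Arad. Additive $\Omega(\log^*\mathrm{OPT})$ gap for bin packing with three items per bin. arXiv:2611.09447, 2026.

[10] W. Fernandez de la Vega and G. S. Lueker. Bin packing can be solved within $1+\epsilon$ in linear time. *Combinatorica*, 1981.

[11] M. Göös, S. Lovett, R. Meka, T. Watson, and D. Zuckerman. Rectangles are nonnegative juntas. *SIAM J. Comput.*, 2016.

[12] M. Göös, T. Pitassi, and T. Watson. Query-to-communication lifting for BPP. *FOCS*, 2017.

[13] J. Håstad. Some optimal inapproximability results. *J. ACM*, 2001.

[14] J. Holmerin. Vertex cover on 4-regular hyper-graphs is hard to approximate within $2-\epsilon$. *STOC*, 2002.

[15] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.

[16] OpenAI. Additive hardness and unbounded configuration gaps in bin packing. Preprint, github.com/openai/math, 2026.

[17] A. Ray and S. Sandeep. Improved hardness of approximation for geometric bin packing. arXiv preprint, 2023.

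[18] R. Raz. A parallel repetition theorem. *SIAM J. Comput.*, 1998.

[19] S. Sandeep. Almost optimal inapproximability of multidimensional packing problems. *FOCS*, 2021.

[20] L. Trevisan. Non-approximability results for optimization problems on bounded degree instances. *STOC*, 2001.
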